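\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbf R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\cm}{\underline c}
\newcommand{\cM}{\overline c}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\bf Proof.}\quad}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}
\title{Stability and asymptotic stability in $L^2$ of the sum of $N$ solitons\\
with possibly equal speeds for subcritical gKdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
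For every subcritical power $1<p<5$, we show that a sum of $N$ distant solitons of the generalized KdV equation is stable and asymptotically stable under perturbations that are small only in $L^2$. The speeds need only be nondecreasing, and no constant depends on their differences. The stability bound and the region of convergence are of optimal order, and the same bound holds in $H^1$. The $L^2$ statement is new even for one soliton of the quartic equation. The proof combines a local smoothing estimate, passed from each soliton to its left neighbor, with a Lyapunov function for the repulsive interaction of the solitons.
\end{abstract}

\section{Introduction}

We study the generalized Korteweg--de Vries equations
\begin{equation}\label{kdv}
u_t+(u_{xx}+f(u))_x=0,\qquad u(0,x)=u_0(x),\qquad x\in\R,
\end{equation}
where $1<p<5$ and $f(u)=|u|^{p-1}u$ or $f(u)=|u|^p$. We refer to $f(u)=u^p$, $p=2,3,4$, as the {\sl classical cases}. Smooth solutions preserve the $L^2$ norm, denoted by $\|\cdot\|$, and the energy
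\[
E(u)=\int \tfrac12u_x^2-F(u),\qquad F(u)=\int_0^uf .
\]

In the classical cases, \eqref{kdv} is globally well-posed in $H^1$ \cite{KPV} and in $L^2$ \cite{Bo,HKV,G}. For general $p$ uniqueness is not known, so we work with all weak solutions that satisfy Kato's identity \cite{K} as an inequality. Let $\psi_\lambda(x)=(1+e^{-\lambda x})^{-1}$. We call a weakly continuous map $u:[0,\infty)\to L^2$ an {\sl admissible solution} if, for all $t,\lambda>0$, we have $\|u(t)\|\le\|u_0\|$ and $\int_0^t\!\int e^{-\lambda|x|}u_x^2<\infty$, if \eqref{kdv} holds in the sense of distributions, and if
\begin{equation}\label{kato}
\int(\psi u^2)(t)\le\int(\psi u^2)(0)+\int_0^t\!\!\int(\psi_t+\psi_{xxx})u^2+\psi_x\big(-3u_x^2+2uf(u)-2F(u)\big)
\end{equation}
whenever $\psi(t,x)=\psi_\lambda(x-\xi(t))$ with $\xi$ absolutely continuous. Every $u_0\in L^2$ has an admissible solution, and every $u_0\in H^1$ has one with $E(u(t))\le E(u_0)$. In the classical cases the usual solutions are admissible. These facts are checked in Appendix B.

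\medskip

The solitons of \eqref{kdv} are the solutions $Q_c(x-x_0-ct)$, $c>0$, where
\[
Q_c(x)=c^{\frac1{p-1}}Q(\sqrt c\,x),\qquad
Q(x)=\Big(\frac{p+1}{2\cosh^2(\frac{p-1}2x)}\Big)^{\frac1{p-1}},\qquad Q_c''+Q_c^p=cQ_c .
\]
Their mass $M(c)=\|Q_c\|^2=c^{\frac{5-p}{2(p-1)}}\|Q\|^2$ increases with $c$. The earlier results closest to ours are the following.

\smallskip

- {\sl In the energy space.} A soliton is stable in $H^1$ \cite{Be,W2}. Its asymptotic stability is due to Pego and Weinstein \cite{PW} for weighted data under a spectral condition, and to Martel and Merle \cite{MM1,MM2,MM3} in $H^1$. Cuccagna and Maeda \cite{CM} reached all $1<p<5$ for $H^1$ solutions. For several solitons, the basic result is that of Martel, Merle and Tsai \cite{MMT}. In the classical cases, for fixed speeds $c_1^0<\dots<c_N^0$, they show that data $\alpha$-close in $H^1$ to a sum of solitons at mutual distances at least $L$ remain within $A_0(\alpha+e^{-\gamma_0L})$ of such a sum, and converge to one on $x>c_1^0t/10$. Their proof needs the strict inequalities, and its constants degenerate with the smallest difference of speeds.

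\smallskip

- {\sl Below the energy space.} For $p=2$, stability in $L^2$ was proved by Merle and Vega \cite{MV} for one soliton and by Alejo, Mu\~noz and Vega \cite{AMV} for $N$ solitons. Orbital stability of multisolitons in negative Sobolev spaces is due to Killip and Vi\c san \cite{KV} for $p=2$ and to Koch and Tataru \cite{KT} for $p=3$. These proofs rest on the integrable structure. Mizumachi and Tzvetkov \cite{MT} recovered the stability of one KdV soliton in $L^2$ by the method of \cite{PW}. For $p=4$, Tao \cite{T} and Koch and Marzuola \cite{KM} treat one soliton with perturbations in $\dot H^{-1/6}$, a space that does not contain $L^2$.

\smallskip

- {\sl Nearly equal speeds.} Mizumachi \cite{Mi} showed, for $p=3,4$ and weighted data, that two nearly equal solitons repel each other. For $p=4$, Martel and Merle \cite{MM4} described this interaction in detail and proved its stability in $H^1$. Their theorem concerns two solitons, and perturbations much smaller than the asymptotic difference of the speeds.

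\medskip

Our main result removes three restrictions from the theorem of \cite{MMT}: finite energy, distinct speeds and integer $p$. It also gives the optimal dependence on the distances.

\begin{theorem}[Stability and asymptotic stability in $L^2$]\label{TH}
Let $1<p<5$, $N\ge1$ and $0<\cm\le\cM$. There are $A_0,\delta_0>0$, depending only on $p,N,\cm,\cM$, with the following property. Let
\[
\cm\le c_1^0\le c_2^0\le\dots\le c_N^0\le\cM,
\]
and let $u_0\in L^2(\R)$, $x_1^0,\dots,x_N^0\in\R$ and $0<\delta\le\delta_0$ satisfy
\begin{equation}\label{hyp}
\Big\|u_0-\sum_{j=1}^NQ_{c_j^0}(\cdot-x_j^0)\Big\|+\sum_{j=1}^{N-1}e^{-\frac12\sqrt{c_j^0}\,(x_{j+1}^0-x_j^0)}\le\delta .
\end{equation}
Then for every admissible solution $u$ of \eqref{kdv} there are $C^1$ functions $y_1,\dots,y_N$ such that:

\smallskip
(i) Stability. For all $t\ge0$,
\begin{equation}\label{stab}
\Big\|u(t)-\sum_{j=1}^NQ_{c_j^0}(\cdot-y_j(t))\Big\|+\sum_{j=1}^{N-1}e^{-\frac12\sqrt{c_j^0}\,(y_{j+1}(t)-y_j(t))}+\sum_{j=1}^N|\dot y_j(t)-c_j^0|\le A_0\delta .
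\end{equation}

(ii) Asymptotic stability. There are $c_1^+\le\dots\le c_N^+$ such that, as $t\to+\infty$, we have $\dot y_j(t)\to c_j^+$, $y_{j+1}(t)-y_j(t)\to+\infty$, and
\begin{equation}\label{asym}
\Big\|u(t)-\sum_{j=1}^NQ_{c_j^+}(\cdot-y_j(t))\Big\|_{L^2(x>\beta t)}\to0,\qquad\text{where }\ \beta=A_0\,\delta^{\frac{4(p-1)}{5-p}} .
\end{equation}

(iii) Energy space. If $u(t)\in H^1$ and $E(u(t))\le E(u_0)$ for all $t\ge0$, then
\begin{equation}\label{stabH}
\sup_{t\ge0}\Big\|u(t)-\sum_{j=1}^NQ_{c_j^0}(\cdot-y_j(t))\Big\|_{H^1}\le A_0\Big(\Big\|u_0-\sum_{j=1}^NQ_{c_j^0}(\cdot-x_j^0)\Big\|_{H^1}+\delta\Big).
\end{equation}
In the classical cases, the $H^1$ solutions of \cite{KPV} satisfy \eqref{asym} in $H^1(x>\beta t)$.
\end{theorem}

{\bf Remark 1.}\quad The bound is optimal. If $N\ge2$, the $c_j^0$ are all equal, $u_0$ is exactly the sum of the solitons and equality holds in \eqref{hyp}, then the first term of \eqref{stab} is eventually at least $\delta/C$, however the $y_j$ are chosen (see \S4.1). So the factor $\frac12$ in \eqref{hyp} cannot be increased. The order of the speeds cannot be dropped either, since \eqref{stab} forces $c_j^0\le c_{j+1}^0+A_0\delta$.

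\medskip

{\bf Remark 2.}\quad The value of $\beta$ is optimal up to the constant. Indeed, \eqref{hyp} allows an additional soliton of norm $\delta/2$ very far to the left. Its speed is of order $\delta^{4(p-1)/(5-p)}$. If all the distances are large enough, it persists, by Theorem \ref{TH} applied with $N+1$ solitons.

\medskip

{\bf Remark 3.}\quad No smallness in $H^1$ is required in (iii). We do not claim that the $c_j^+$ are distinct, and we do not describe the remainder in the region $x<\beta t$.

\medskip

Since equal speeds are allowed, Theorem \ref{TH} also controls all the successive interactions of any number of nearly equal solitons.

\begin{corollary}[Nearly equal solitons in arbitrary order]\label{COR}
In the classical cases, let $c>0$ and $N\ge2$. There are $A_1,\delta_1>0$ such that if $u_0=\sum_jQ_{c_j}(\cdot-x_j)+v_0$ and
\[
\|v_0\|+\sum_j|c_j-c|+\sum_{j<N}e^{-\frac12\sqrt c\,(x_{j+1}-x_j)}\le\delta\le\delta_1,
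\]
then for every $t\in\R$ there are $y_j(t)$ such that the $L^2$ solution of \eqref{kdv} satisfies
\[
\Big\|u(t)-\sum_jQ_c(\cdot-y_j(t))\Big\|\le A_1\delta,\qquad \sqrt c\,(y_{j+1}(t)-y_j(t))\ge2|\log\delta|-A_1 .
\]
The same is true with both $L^2$ norms replaced by $H^1$ norms.
\end{corollary}

We now outline the proof. Write $u=\sum Q_{c_j(t)}(\cdot-x_j(t))+\e$ and first neglect $\e$. The parameters then obey a system of Toda type,
\[
\dot x_j=c_j,\qquad \frac d{dt}M(c_j)=-\partial_{x_j}V,
\]
where $V>0$ is a sum of repulsive pair potentials (for $N=2$, compare \cite{Mi,MM4}). Because the $c_j^0$ are ordered, a quantity $H\sim V+\sum|c_j-c_j^0|^2$ is nonincreasing to leading order, so $H\ls\delta^2$. Moreover, $\sum jM(c_j)$ increases at a rate comparable to $V$, so $\int V\,dt\ls\delta$. In particular $\int V^{3/2}dt\ls\delta^2$.

The conservation laws do not control the influence of $\e$ on this system. The energy may be infinite. Even when it is finite, $H$ and $\|\e\|_{H^1}^2$ enter the conserved functional with opposite signs if the speeds are equal. We prove instead that the local $H^1$ norms of $\e$ near the solitons are square integrable in time. As in \cite{CM} for one soliton in $H^1$ (see also \cite{MT}), we combine a Kato type inequality with a linear estimate for a truncation of $\e$. Radiation crosses the solitons from right to left. This makes the resulting inequalities triangular, with no reference to relative speeds, and their nonlinear terms only require $\|\e\|$ to be small. For $p>\frac32$, the square of the source of $\e$ is $o(V^{3/2})$, which closes the estimates. For $p\le\frac32$ we first correct the sum of solitons (Appendix A).

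\section{Decomposition and properties of solutions near $N$ solitons}

The constants in $\ls$, $\sim$ and $O(\cdot)$ depend only on $p,N,\cm,\cM$, and on the exponents and orders of differentiation that appear. The $L^2$ scalar product is $\la\cdot,\cdot\ra$. For $2\le r\le6$, $\lambda>0$ and $y\in\R$,
\begin{equation}\label{GN}
\int e^{-\lambda|x-y|}|v|^r\ls\lambda^{-\frac{6-r}2}\|v\|^{r-2}\int e^{-\lambda|x-y|}(v_x^2+\lambda^2v^2).
\end{equation}
To see this, scale to $\lambda=1$ and sum over unit intervals $I$ the inequality $\int_I|v|^r\ls\|v\|_{L^2(I)}^{r-2}\|v\|_{H^1(I)}^2$, a consequence of the Gagliardo--Nirenberg inequality.

\subsection{Interaction of the solitons}

Let $\Omega$ be the set of $\Gamma=(c_1,\dots,c_N,x_1,\dots,x_N)$ with $\cm/2<c_j<2\cM$ and $x_{j+1}-x_j>3$. Put
\[
R_j=Q_{c_j}(\cdot-x_j),\qquad R=\sum_jR_j,\qquad \Sigma=\sum_{j<k}R_jR_k,\qquad S=f(R)-\sum_jf(R_j),
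\]
\[
W_{jk}=e^{-\min(\sqrt{c_j},\sqrt{c_k})|x_j-x_k|},\qquad W=\sum_{j<k}W_{jk},\qquad D=\sum_{j<k}|c_j-c_k|W_{jk}.
\]
We have $Q_c\sim e^{-\sqrt c|x|}$, $|Q_c'|\le\sqrt c\,Q_c$, $|\partial_x^nQ_c|\ls Q_c$ and $|\partial_c\partial_x^nQ_c|\ls(1+|x|)Q_c$. Hence, for $j\ne k$,
\begin{equation}\label{pair}
R_jR_k\ls\min(W_{jk},R^2),\qquad \int(1+|x-x_j|+|x-x_k|)R_jR_k\ls W^{7/8}.
\end{equation}

\begin{lemma}[Pointwise interaction bounds]\label{INT}
Let $q=\min(2,\frac{p+1}2)$. For $n\ge0$, $0\le\theta\le1$ and all $j$,
\begin{gather}
|\partial_x^nS|+|f'(R)-f'(R_j)|R_j\ls R^{p-2}\Sigma\ls W^\theta R^{p-2\theta},\label{S1}\\
|S-f'(R_j)(R-R_j)|\,R_j\ls\Sigma^q.\label{S2}
\end{gather}
\end{lemma}

\pf Fix $x$ and let $r=R-R_j$, so that $R_jr\le\Sigma$. First choose $j$ with $R_j(x)$ maximal. Differentiating $S=pr\int_0^1(R_j+\tau r)^{p-1}d\tau-\sum_{k\ne j}R_k^p$ gives $|\partial_x^nS|\ls R^{p-1}r\ls R^{p-2}\Sigma$.

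Now let $j$ be arbitrary, and consider the two other quantities. If $r\le R_j$, Taylor's formula bounds them by $CR_j^{p-1}r$ and by $C(R_j^{p-1}r^2+R_jr^p)\ls(R_jr)^q$. If $r>R_j$, then $R_j\le2\Sigma/R$, and they are bounded by $CR^{p-1}R_j$ and by $C(R^{p-3}\Sigma^2+R_j^pr)\ls\Sigma^q$. The last inequality in \eqref{S1} follows from \eqref{pair}. \qed

\begin{lemma}[Approximate profile]\label{PROF}
There are $0<\kappa\le\min(\frac18,\frac{p-1}3)$ and functions $U=R+P$, with $P\ge0$, such that $U,U_x,U_{xx}$ are $C^1$ in $\Gamma\in\Omega$ and $|\partial_x^nU|\ls R$ for all $n\ge0$. Moreover, if
\[
\mathcal E=\sum_jc_j\partial_{x_j}U+(U_{xx}+f(U))_x,\qquad \eta=\big(W^\kappa(D+W^{3/2})\big)^{1/2},
\]
then for $n=0,1,2$,
\begin{equation}\label{prof}
|\partial_x^nP|\ls W^{\frac12+\kappa}R^\kappa,\qquad|\partial_x^n\nabla_\Gamma P|\ls W^\kappa R^\kappa,\qquad|\partial_x^n\mathcal E|\ls\eta R^\kappa .
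\end{equation}
\end{lemma}

\pf If $p>\frac32$, take $P=0$. Then $\mathcal E=S_x$, and we use \eqref{S1} with $\frac34<\theta<\min(1,\frac p2)$. The case $p\le\frac32$ is treated in Appendix A. \qed

We fix $b=\frac\kappa4\sqrt{\cm/2}$ and set $\rho_j=e^{-4b|x-x_j|}$ and $\rho=\sum\rho_j$. Thus $R_j^\kappa\ls\rho_j$ and $R^\kappa\ls\rho$.

\subsection{Decomposition of the solution and modulation estimates}

Let $u$ be an admissible solution and let $\delta_*>0$ be small. We say that $u$ is {\sl decomposed on $[0,T]$} if there is an absolutely continuous path $\Gamma:[0,T]\to\Omega$ such that $\e=u-U$ satisfies
\begin{equation}\label{orth}
\la\e,R_j\ra=\la\e,R_j'\ra=0\quad(1\le j\le N),\qquad \mathcal M+W+\sum_j|c_j-c_j^0|^2\le\delta_*^2 .
\end{equation}
Here
\[
\mathcal M(t)=\|u_0\|^2-2\la u(t),U\ra+\|U\|^2 .
\]
This function is continuous, $\|\e(t)\|^2\le\mathcal M(t)$, and $\mathcal M(0)=\|\e(0)\|^2$. Until the end of the proof of Proposition \ref{AP}, we assume that $u$ is decomposed on $[0,T]$. The letter $\omega$ stands for any number $C\delta_*^\gamma$ with $C,\gamma>0$ fixed. All other constants are independent of $\delta_*$ and $T$.

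We use the notation
\begin{gather*}
J_j=\int e^{-2b|x-x_j|}\e^2,\qquad K_{j,s}=\int e^{-b|x-x_j-s|}(\e_x^2+\e^2),\qquad K=\sum_jK_{j,0},\\
m_j=|\dot c_j|+|\dot x_j-c_j|,\qquad m=\sum_jm_j,\\
g=f(U+\e)-f(U),\qquad \NN=g-f'(U)\e,\qquad G=F(U+\e)-F(U)-f(U)\e .
\end{gather*}
Note that $J_j\le\min(K_{j,0},\delta_*^2)$. The function $K$ is integrable on $[0,T]$, but it need not be bounded. The remainder solves
\begin{equation}\label{eqe}
\e_t+(\e_{xx}+g)_x=-\Psi,\qquad
\Psi=U_t+(U_{xx}+f(U))_x=\mathcal E+\sum_j\big(\dot c_j\partial_{c_j}U+(\dot x_j-c_j)\partial_{x_j}U\big).
\end{equation}
By \eqref{GN}, equations \eqref{kdv} and \eqref{eqe} may be tested against functions that are smooth and exponentially decaying in $x$ and absolutely continuous in $t$. Lemma \ref{PROF} gives
\begin{equation}\label{Psi}
|\partial_x^n\Psi|\ls\sum_k(m_k+\omega m+\eta)\rho_k,\qquad n\le2 .
\end{equation}
Separating the cases $|\e|\le U/2$ and $|\e|>U/2$, we find
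\begin{equation}\label{N}
|\NN|\ls R^{p-2}\e^2+\mathbf 1_{p>2}|\e|^p,\qquad\text{hence}\qquad R|\NN|\ls\rho\,(\e^2+\mathbf 1_{p>2}|\e|^p).
\end{equation}
Finally, by \eqref{GN},
\begin{equation}\label{Nloc}
\int e^{b|x-x_k|}\rho_k\,(\e^2+\mathbf 1_{p>2}|\e|^p)\ls J_k+\omega K .
\end{equation}

\begin{lemma}[Modulation, mass and energy estimates]\label{MOD}
Let $\mathcal F=E(U)-\la U_{xx}+f(U),\e\ra$. Almost everywhere on $[0,T]$,
\begin{gather}
m_j\ls J_j^{1/2}+\omega K^{1/2}+K+\eta,\qquad m\ls\omega+K,\label{mod}\\
(m_j+\omega m+\eta)J_j^{1/2}\ls J_j+\omega K+\eta^2,\label{mod2}\\
|\dot{\mathcal M}|+|\dot{\mathcal F}|\ls K+\eta^2 .\label{MF}
\end{gather}
\end{lemma}

\pf Let $Z=R_j$ or $R_j'$. Differentiating $\la\e,Z\ra=0$ gives
\[
\la\Psi,Z\ra=\la\e,Z_t+Z_{xxx}+f'(U)Z_x\ra+\la\NN,Z_x\ra=O\big((1+m_j)J_j^{1/2}+K\big).
\]
By parity, \eqref{pair} and \eqref{prof}, the left side equals $\frac12M'(c_j)\dot c_j$ or $-\|R_j'\|^2(\dot x_j-c_j)$, up to $O(\eta+\omega m)$. So $m_j\ls J_j^{1/2}+K+\eta+\omega m$. Summing in $j$ gives $m\ls\sum J_j^{1/2}+K+\eta$, and \eqref{mod} follows. Since $J_j^{1/2}\le\min(\omega,K^{1/2})$, so does \eqref{mod2}.

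Write $E'(U)=-U_{xx}-f(U)$ and $E''(U)=-\partial_x^2-f'(U)$. Then
\[
U_t=\partial_xE'(U)+\Psi,\qquad u_t=\partial_x\big(E'(U)+E''(U)\e-\NN\big).
\]
We insert these in $\dot{\mathcal M}=-2\la u_t,U\ra-2\la\e,U_t\ra$ and $\dot{\mathcal F}=\la E'(U),u_t\ra+\la E''(U)U_t,\e\ra$. The terms containing neither $\NN$ nor $\Psi$ cancel, which leaves
\[
\dot{\mathcal M}=-2\la\NN,U_x\ra-2\la\e,\Psi\ra,\qquad
\dot{\mathcal F}=\la\NN,\partial_xE'(U)\ra+\la\e,E''(U)\Psi\ra .
\]
Now \eqref{MF} follows from \eqref{Psi}--\eqref{Nloc} and \eqref{mod2}. \qed

\subsection{Almost monotonicity of the mass of the remainder}

The next lemma adapts the monotonicity formulas of \cite{MMT,MM2}. The weight may now cross the solitons, and soliton $k$ contributes only in proportion to the value of the weight at $x_k$.

\begin{lemma}[Weighted mass of $\e$]\label{MONO}
There is $C_1>0$ such that the following holds. Let $0<\lambda\le b$, let $\xi$ be absolutely continuous, and let $\psi=\psi_\lambda(x-\xi(t))$. If $C_1\|\e\|^{p-1}\le\lambda^{(5-p)/2}$ on $[0,T]$, then for $t\le T$,
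\begin{multline}\label{mono}
\int(\psi\e^2)(t)+\int_0^t\!\!\int\psi_x\big(2\e_x^2+(\dot\xi-2\lambda^2)\e^2\big)\\
\le\int(\psi\e^2)(0)+C\sum_k\int_0^t\psi_\lambda(x_k-\xi)\,(J_k+\omega K+\eta^2).
\end{multline}
\end{lemma}

\pf We have $\e^2=u^2-(2uU-U^2)$, and the time derivative of $\int\psi(2uU-U^2)$ is given by the weak form of \eqref{kdv}. Subtracting it from \eqref{kato} and using $G_x=g\e_x+\NN U_x$, we obtain
\[
\Big[\int\psi\e^2\Big]_0^t\le\int_0^t\!\!\int(\psi_t+\psi_{xxx})\e^2-3\psi_x\e_x^2+2\psi_x(\e g-G)-2\psi U_x\NN-2\psi\e\Psi .
\]
The rearrangement uses only integrations by parts in $x$ at a fixed time. By density it is valid whenever $u_x(t)$ lies in all the spaces $L^2(e^{-\lambda'|x|}dx)$, $\lambda'>0$, hence for almost every $t$.

The weight satisfies
\[
\psi_x\sim\lambda e^{-\lambda|x-\xi|},\qquad|\psi_{xxx}|\le\lambda^2\psi_x,\qquad\psi_x\le b\psi,\qquad\psi\le e^{b|x-x_k|}\psi_\lambda(x_k-\xi).
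\]
Also $|\e g-G|\ls\rho\e^2+|\e|^{p+1}$. By \eqref{GN}, the term $|\e|^{p+1}$ contributes at most $\int\psi_x(\e_x^2+\lambda^2\e^2)$ if $C_1$ is large. By \eqref{Psi}--\eqref{Nloc} and \eqref{mod2}, the remaining terms satisfy
\[
\int\psi\big(\rho\e^2+R|\NN|+|\e\Psi|\big)\ls\sum_k\psi_\lambda(x_k-\xi)(J_k+\omega K+\eta^2).
\]
This proves \eqref{mono}. \qed

\subsection{Decay of the linearized flow}

The following estimate is that of Pego and Weinstein \cite{PW}, whose spectral condition was verified for all $1<p<5$ in \cite{CM}. We include a short proof, based on Martel's virial identity for the dual problem \cite{Ma,MM3}.

\begin{lemma}[Linear decay]\label{LIN}
Let $c\in[\cm,\cM]$, $a=\frac b4\sqrt{c/\cM}$, $L=-\partial_x^2+c-f'(Q_c)$ and $\A=\partial_xL$. Let $X,Y$ be the spaces with norms $\|h\|_X=\|e^{ax}h\|$ and $\|h\|_Y=\|e^{ax}h\|_{H^{-1}}$. Then $\A$ generates a semigroup on $X$. It commutes with a bounded projection $\Pi$ whose kernel is spanned by $Q_c'$ and $\partial_cQ_c$, and for some $\gamma>0$ independent of $c$,
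\begin{gather}
\|\Pi e^{t\A}h\|_X\ls e^{-\gamma t}\min\big(\|h\|_X,\ t^{-1/2}\|h\|_Y\big),\label{lin}\\
\|h\|_X\ls\|\Pi h\|_X+|\la h,Q_c\ra|+|\la h,Q_c'\ra| .\label{coer}
\end{gather}
\end{lemma}

\pf By scaling we may take $c=1$, with a fixed $a<\min(1,p-1)$. Let $\A_0=\partial_x-\partial_x^3$. For $\zeta=-s+ik$,
\begin{equation}\label{symb}
\re(\zeta-\zeta^3)=-s(1-s^2)-3sk^2 .
\end{equation}
So $e^{t\A_0}$ has norm at most $e^{-a(1-a^2)t}$ on $X$, and norm $O(t^{-1/2})$ from $Y$ to $X$. Duhamel's formula then defines $e^{t\A}$ and gives it the same smoothing bound for $t\le1$. For $t>0$ the operator $e^{t\A_0}\partial_xf'(Q)$ is compact on $X$, and therefore so is $e^{t\A}-e^{t\A_0}$.

Thus the semigroup is quasi-compact. By \cite[Theorem V.3.7]{EN}, the spectrum of $\A$ in $\re z\ge0$ consists of finitely many eigenvalues of finite algebraic multiplicity, and $e^{t\A}$ decays exponentially on the complementary spectral subspace. Let $\Pi$ be the spectral projection onto that subspace. Then \eqref{lin} holds, and we have to identify $\ker\Pi$.

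Suppose $\A h=zh$ with $h\in X$, $\re z\ge0$ and $z\ne0$. All derivatives of $h$ lie in $X$, so $f'(Q)h$ and its derivatives decay exponentially at both ends. By \eqref{symb}, the equation $\zeta-\zeta^3=z$ has no root with $-a\le\re\zeta<0$. It has an imaginary root $ik$ only if $z=i(k+k^3)$, and this root is then unique and simple. We shift the contour in the Fourier representation of $h=-(z-\A_0)^{-1}(f'(Q)h)_x$. This shows that, at $-\infty$, $h$ equals $h_0e^{ikx}$ plus a term that decays exponentially with its derivatives, where $h_0=0$ if $\re z>0$. Let $v=Lh$, so that $v'=zh$.

If $\re z>0$, the real part of $z\int h\bar v=\int v'\bar v$ gives $\int\bar hLh=0$. Also $z\int hQ=-\int hLQ'=0$. Since $L$ is positive definite on the orthogonal complement of $Q$ and $Q'$ \cite{W1}, $h$ is a multiple of $Q'$. Hence $zh=0$.

If $\re z=0$, the function $|v|^2+2\re(zh\bar h')$ has zero derivative. Its limits at $+\infty$ and $-\infty$ are $0$ and $(1+k^2)(1+3k^2)|h_0|^2$, so $h_0=0$. Let $\vartheta=-Q'/Q=\tanh(\frac{p-1}2x)$. Integration by parts and the relation $-\vartheta''+(1-f'(Q))\vartheta=\vartheta^3-3\vartheta\vartheta'$ give Martel's identity
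\[
-\re\int\vartheta\,\bar v\,Lv'=\frac32\int\vartheta'\,|v'+\vartheta v|^2 .
\]
The left side vanishes because $Lv'=zv$. So $v$ is a multiple of $Q$. Then $zv=Lv'=0$, and again $h=0$.

Finally, for $h\in X$, the equation $\A h=0$ means $Lh=0$, so $h$ is a multiple of $Q'$. We have $\A\partial_cQ_c=-Q_c'$. The Jordan chain stops there, because the range of $\A$ is orthogonal to $Q$ while $\la\partial_cQ_c,Q_c\ra=\frac12M'(c)>0$. This identifies $\ker\Pi$. The pairing between $\ker\Pi$ and the span of $Q,Q'$ is nondegenerate, which gives \eqref{coer}. \qed

\section{Proof of the stability in $L^2$}

Theorem \ref{TH} (i) will follow by continuation from the next statement.

\begin{proposition}[A priori estimate]\label{AP}
There are $\delta_*,C_2>0$ such that if $u$ is decomposed on $[0,T]$ and $\mathcal M+W+\sum|c_j-c_j^0|^2\le\alpha^2$ at $t=0$, then
\begin{equation}\label{ap}
\sup_{[0,T]}\Big(\mathcal M+W+\sum_j|c_j-c_j^0|^2\Big)+\int_0^T(K+\eta^2)\le C_2\alpha^2,\qquad\int_0^TW\le C_2\alpha .
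\end{equation}
\end{proposition}

We first estimate the remainder in terms of the interaction. The order of the speeds plays no role in this step.

\begin{lemma}[Local smoothing near the solitons]\label{SMO}
If $\delta_*$ is small enough, then
\[
\int_0^TK\ls\|\e(0)\|^2+\int_0^T\eta^2 .
\]
\end{lemma}

\pf Let $B=\|\e(0)\|^2+\int_0^T(\omega K+\eta^2)$. Let $A\ge1$ be a large number, which is fixed before $\delta_*$. Only the constants written $C_A$ depend on it. Fix $j$.

\medskip
{\sl Step 1. Monotonicity.}\quad Apply Lemma \ref{MONO} with $\lambda=b$ and $\xi=x_j+s$, where $|s|\le A$. By \eqref{mod}, $\dot\xi-2b^2\ge\cm/4-CK$, and $K\int\psi_x\e^2\le\omega K$. For $k<j$ we have $\psi_b(x_k-\xi)\le e^{bA}e^{-b(x_j-x_k)}\le C_A\omega$. Therefore
\begin{equation}\label{step1}
\int_0^TK_{j,s}\ls\psi_b(-s)\int_0^TJ_j+\sum_{k>j}\int_0^TJ_k+C_AB .
\end{equation}

{\sl Step 2. Truncation.}\quad We use Lemma \ref{LIN} with $c=c_j^0$, and write all functions in the variable $y=x-x_j(t)$. Let $\chi(y)=\chi_0(|y|-A)$, where $\chi_0$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $I=[-A-1,A+1]$ and $w=\chi\e$. By \eqref{eqe},
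\[
w_t=\A w+\Xi,\qquad\Xi=[\chi,\A]\e+\chi\partial_y\big((\dot x_j-c)\e+(f'(Q_c)-f'(U))\e-\NN\big)-\chi\Psi .
\]
We estimate the three terms in $Y$.

The commutator is of order two, with bounded coefficients supported in $A\le|y|\le A+1$. Thus
\[
\|[\chi,\A]\e\|_Y\ls e^{aA}K_{j,A}^{1/2}+e^{-aA}K_{j,-A}^{1/2}.
\]

On $I$ we have $R_j\ge1/C_A$. So $R_k\le C_AW$ there for $k\neq j$, and $|f'(Q_c)-f'(U)|\le C_A\omega$. Next, $|\dot x_j-c|\ls\omega+K$ and $\|\e\|_{L^2(I)}\le\min(\omega,C_AK^{1/2})$. For $2\le r\le5$, the Gagliardo--Nirenberg inequality gives $\||\e|^r\|_{L^2(I)}\le C_A\|\e\|^{r-2}K$, so $\|\NN\|_{L^2(I)}\le C_AK$ by \eqref{N}. Hence the second term has norm at most $C_A(\omega K^{1/2}+K)$.

For the third term, let $\Psi_0=\dot c_j\partial_cQ_c-(\dot x_j-c_j)Q_c'$, which belongs to $\ker\Pi$. On $I$ we have $|\Psi-\Psi_0|\le C_A(\eta+\omega m)$ by \eqref{prof}. Moreover $\|(1-\chi)\Psi_0\|_X\ls e^{-bA}m_j$.

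Together with \eqref{mod}, these bounds give $\|\Xi+\Psi_0\|_Y\ls\phi+C_AK$, where
\[
\phi^2=e^{2aA}K_{j,A}+e^{-2aA}K_{j,-A}+e^{-2bA}K_{j,0}+C_A(\omega K+\eta^2).
\]
Since $\Xi\in L^1(0,T;Y)$, Duhamel's formula applies to $w$. By \eqref{lin},
\[
\|\Pi w(t)\|_X\ls e^{-\gamma t}\|w(0)\|_X+\int_0^t\frac{e^{-\gamma(t-\tau)}}{\sqrt{t-\tau}}\,(\phi+C_AK)(\tau)\,d\tau .
\]
Multiply by $\|\Pi w(t)\|_X$ and integrate in $t$. The kernel is integrable. For the term containing $C_AK$ we use $\|\Pi w\|_X\le C_A\omega$, and for the others the inequalities of Cauchy--Schwarz and Young. This yields
\[
\int_0^T\|\Pi w\|_X^2\ls\int_0^T\phi^2+C_AB .
\]

By \eqref{orth}, $|\la w,Q_c\ra|+|\la w,Q_c'\ra|\ls(e^{-bA}+\omega)K_{j,0}^{1/2}$. Also $J_j\le\|w\|_X^2+e^{-bA}K_{j,0}$. Using \eqref{coer} and $a\le b/4$, we arrive at
\begin{equation}\label{step2}
\int_0^TJ_j\ls e^{2aA}\int_0^TK_{j,A}+e^{-2aA}\int_0^T(K_{j,-A}+K_{j,0})+C_AB .
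\end{equation}

{\sl Step 3. Induction from right to left.}\quad Insert \eqref{step1} in \eqref{step2}. Since $\psi_b(-A)\le e^{-bA}\le e^{-4aA}$,
\[
\int_0^TJ_j\le Ce^{-2aA}\int_0^TJ_j+C_A\Big(\sum_{k>j}\int_0^TJ_k+B\Big).
\]
As $a\ge\frac b4\sqrt{\cm/\cM}$, we can fix $A$ so that $Ce^{-2aA}\le\frac12$ for every $j$. Taking $j=N,N-1,\dots,1$ in turn, we get $\int_0^TJ_j\ls B$. Then \eqref{step1} with $s=0$ gives $\int_0^TK\ls B$. For small $\delta_*$, the term $\omega\int_0^TK$ in $B$ is absorbed. \qed

We turn to the motion of the solitons. Define
\[
V=\sum_{j<k}V_{jk},\qquad V_{jk}=\la f(R_j),R_k\ra+\la f(R_k),R_j\ra,\qquad\Phi_{jk}=\partial_{x_j}V_{jk}=-\partial_{x_k}V_{jk},
\]
and the corrected masses $\mu_j=\la2u-R,R_j\ra$. By \eqref{orth}, \eqref{pair} and \eqref{prof},
\begin{equation}\label{mu}
\mu_j=\la R+2P,R_j\ra=M(c_j)+O(W^{\frac12+\kappa}).
\end{equation}

\begin{lemma}[Repulsive exchange of mass]\label{FORCE}
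For $j<k$ we have $V_{jk}\sim\Phi_{jk}\sim W_{jk}$. For all $j$ we have $|\partial_{c_j}V|\ls W^{7/8}$ and
\begin{equation}\label{force}
|\dot\mu_j+\partial_{x_j}V|\ls K+W^{1+\kappa}.
\end{equation}
\end{lemma}

\pf {\sl Step 1. The potential.}\quad Let $\nu=\min(\sqrt{c_j},\sqrt{c_k})$ and $y=x_k-x_j>3$. The upper bounds on $V_{jk}$ and $\Phi_{jk}$ follow from $\int e^{-p\nu|x|}e^{-\nu|x-y|}dx\ls e^{-\nu y}$, and the bound on $\partial_{c_j}V$ from \eqref{pair}. Each of the two terms of $V_{jk}$ has the form $(h_1*h_2)(y)$, with $h_1,h_2$ positive, even and decreasing on $\R_+$. Therefore
\[
-(h_1*h_2)'(y)=\int_0^\infty|h_1'(x)|\,\big(h_2(y-x)-h_2(y+x)\big)\,dx
\]
has a nonnegative integrand. In one of the two terms, $h_2=Q_{\nu^2}$. For that term, the interval $1\le x\le2$ contributes at least $e^{-\nu y}/C$, both to this integral and to $(h_1*h_2)(y)$.

\medskip
{\sl Step 2. The derivative of $\mu_j$.}\quad Write $\partial_tR_k=-c_kR_k'+r_k$, so that $|r_k|\ls m_k(1+|x-x_k|)R_k$. Let $v=u-R=\e+P$. From \eqref{kdv} and $R_j'''-c_jR_j'=-f'(R_j)R_j'$,
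\begin{align*}
\dot\mu_j={}&2\la f(u)-f'(R_j)u,R_j'\ra+\sum_{k\ne j}(c_j-c_k)\la R_k,R_j'\ra\\
&+2\la v,r_j\ra+\sum_{k\ne j}\big(\la R_k,r_j\ra-\la r_k,R_j\ra\big).
\end{align*}
The second line is $O(m(J_j^{1/2}+W^{\frac12+\kappa}))$. This is $O(K+W^{1+\kappa})$ by \eqref{mod} and $\eta^2\ls W^{1+\kappa}$. In the first line we expand
\begin{align*}
f(u)-f'(R_j)u={}&\sum_{k\ne j}f(R_k)+\big[f(R_j)-f'(R_j)R_j\big]+\big[S-f'(R_j)(R-R_j)\big]\\
&+\big[(f'(R)-f'(R_j))v\big]+\big[f(R+v)-f(R)-f'(R)v\big].
\end{align*}
The first bracket is orthogonal to $R_j'$. The second contributes $O(\int\Sigma^q)=O(W^{1+\kappa})$, by \eqref{S2}. The third contributes $O(W^{\frac12+\kappa}\int\rho|v|)$, by \eqref{S1}. The fourth contributes $O(\int\rho(v^2+\mathbf 1_{p>2}|v|^p))$, as in \eqref{N}. By \eqref{prof} and \eqref{Nloc}, the last two are $O(K+W^{1+\kappa})$.

Finally, the equations of $R_j$ and $R_k$ give
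\[
(c_j-c_k)\la R_k,R_j'\ra=-\la f(R_j),R_k'\ra-\la f(R_k),R_j'\ra .
\]
So the main part of $\dot\mu_j$ is $\sum_{k\ne j}\big(\la f(R_k),R_j'\ra-\la f(R_j),R_k'\ra\big)=-\partial_{x_j}V$. \qed

\noindent{\bf Proof of Proposition \ref{AP}.}\quad We may assume $\alpha\le1$. Let $\tilde c_j=M^{-1}(\mu_j)$, so that $\tilde c_j=c_j+O(W^{\frac12+\kappa})$ by \eqref{mu}. Set
\[
H=V+\sum_j\int_{M(c_j^0)}^{\mu_j}\big(M^{-1}(s)-c_j^0\big)\,ds,\qquad
D_0=-\sum_jc_j^0\partial_{x_j}V=\sum_{j<k}(c_k^0-c_j^0)\Phi_{jk}.
\]
Every term of $D_0$ is nonnegative. This is the only use of the order of the speeds in this proof. By Lemma \ref{FORCE},
\begin{equation}\label{HD}
H\sim W+\sum_j|c_j-c_j^0|^2,\qquad\eta^2\le\omega(D+W^{3/2})\le\omega(D_0+H^{1/2}W).
\end{equation}
Differentiating $H$, we find
\[
\dot H+D_0=\sum_j\Big((\dot x_j-\tilde c_j)\partial_{x_j}V+\dot c_j\partial_{c_j}V+(\tilde c_j-c_j^0)(\dot\mu_j+\partial_{x_j}V)\Big).
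\]
By Lemma \ref{FORCE}, the right side is $O\big(mW^{7/8}+H^{1/2}(K+W^{1+\kappa})\big)$. By \eqref{mod}, we have $mW^{7/8}\ls W^{1/8}(K+\eta^2+W^{3/2})$. Hence
\begin{equation}\label{dH}
|\dot H+D_0|\le\omega(K+\eta^2+H^{1/2}W).
\end{equation}
Lemma \ref{FORCE} also gives
\[
\frac d{dt}\sum_jj\mu_j=\sum_{j<k}(k-j)\Phi_{jk}+O(K+\omega W)\ge\frac WC-CK .
\]
Let $h=\sup_{[0,T]}H^{1/2}$ and $\Lambda=h^2+\int_0^T(D_0+K)$, which is finite. Since $\mu_j-M(c_j^0)=O(h)$, we obtain
\begin{equation}\label{intW}
\int_0^TW\ls h+\int_0^TK,\qquad\text{hence}\qquad\int_0^TH^{1/2}W\ls\Lambda .
\end{equation}
Then $\int_0^T\eta^2\le\omega\Lambda$ by \eqref{HD}. Lemma \ref{SMO} and the integral of \eqref{dH} now give $\Lambda\ls\alpha^2+\omega\Lambda$. For small $\delta_*$ it follows that $\Lambda\ls\alpha^2$. The bound on $\mathcal M$ follows from \eqref{MF}, and the bound on $\int W$ from \eqref{intW}. \qed

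\noindent{\bf Proof of Theorem \ref{TH} (i).}\quad Consider
\[
\Theta(t,\Gamma)=\big(\la u(t)-U,R_j\ra,\ \la u(t)-U,R_j'\ra\big)_{1\le j\le N}.
\]
This map is absolutely continuous in $t$, locally uniformly in $\Gamma$. Its Jacobian matrix in $\Gamma$ is continuous in $(t,\Gamma)$. Up to $O(\|u(t)-U\|+W^\kappa)$, this matrix is diagonal, with entries $-\frac12M'(c_j)$ and $\|Q_{c_j}'\|^2$.

Let $\Gamma^0=(c_j^0,x_j^0)_j$. By \eqref{hyp}, $W(\Gamma^0)\ls\delta^2$. For $|\Gamma-\Gamma^0|\ls\delta$ we therefore have $W\ls\delta^{2-C\delta}\ls\delta^2$ and $\|u_0-U\|\ls\delta$. The contraction principle gives a zero $\Gamma(0)$ of $\Theta(0,\cdot)$ with $|\Gamma(0)-\Gamma^0|\ls\delta$. By the implicit function theorem, $u$ is decomposed on a short interval, and Proposition \ref{AP} applies with $\alpha=C\delta$.

Choose $\delta_0$ so that $C_2\alpha^2\le\delta_*^2/2$. If the maximal time $T^*$ of decomposition were finite, $\dot\Gamma$ would be integrable on $[0,T^*)$ by \eqref{mod} and \eqref{ap}. Then \eqref{orth} would hold at $T^*$ with strict inequality, and the implicit function theorem would extend $\Gamma$ past $T^*$. So \eqref{ap} holds with $T=\infty$ and $\alpha=C\delta$.

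Since $\dot x_j$ may be unbounded, we regularize the positions. Let
\[
z_j(t)=\int_0^te^{s-t}(\dot x_j-c_j)(s)\,ds,\qquad y_j=x_j-z_j .
\]
Then $\dot y_j=c_j+z_j$ is continuous. By \eqref{mod} and \eqref{ap}, $m$ has norm $O(\delta)$ in $L^1(\R_+)+L^2(\R_+)$. So $|z_j|\ls\delta$, and $z_j(t)\to0$ as $t\to+\infty$. We also have $\|\e\|+\|P\|_{H^1}+|c_j-c_j^0|\ls\delta$ and
\[
e^{-\sqrt{c_j^0}\,(x_{j+1}-x_j)}\le W^{1-C\delta}\ls\delta^2 .
\]
These bounds give \eqref{stab}. \qed

\section{Proof of the asymptotic stability and of the $H^1$ estimates}

We keep the decomposition of \S3. The functions $K$, $\eta^2$ and $W$ are integrable on $\R_+$.

\subsection{Convergence of the speeds}

By Lemma \ref{FORCE} and \eqref{mod}, $|\dot\mu_j|+|\dot V|\ls W+K+\eta^2$. So $\mu_j$ and $V$ have limits as $t\to+\infty$. Since $V\sim W$ is integrable, $W\to0$. Hence $y_{j+1}-y_j\to+\infty$ and $\|P\|_{H^1}\to0$. By \eqref{mu}, $c_j$ has a limit $c_j^+$, and $\dot y_j=c_j+z_j\to c_j^+$. The $y_j$ stay ordered, so $c_1^+\le\dots\le c_N^+$. Moreover,
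\begin{equation}\label{Ulim}
\Big\|U-\sum_jQ_{c_j^+}(\cdot-y_j)\Big\|_{H^1}\to0 .
\end{equation}

We can now justify Remark 1. There $c_j^0=c$ for all $j$, so $D_0=0$, and $H(0)\gtrsim W(\Gamma^0)^{1+C\delta}\gtrsim\delta^2$. By \eqref{ap}, we may take $\delta_*=C\delta$ in \eqref{dH}. This gives $\sup_t|H(t)-H(0)|=o(\delta^2)$ as $\delta\to0$. Since $W\to0$, there is $j$ with $|c_j^+-c|\gtrsim\delta$.

By \eqref{asym}, proved below, $u(t,\cdot+y_j(t))\rightharpoonup Q_{c_j^+}$. Any weak limit of sums of $N$ translates of $Q_c$ has norm $0$, $\|Q_c\|$, or at least $\sqrt2\|Q_c\|$. Therefore the lower limit of the distance from $u(t)$ to such sums is at least $\big|\|Q_{c_j^+}\|-\|Q_c\|\big|\gtrsim\delta$.

\subsection{Asymptotic behavior on $x>\beta t$}

Let $\beta$ be as in \eqref{asym} and $\lambda=\sqrt\beta/4$. Then $\lambda^{(5-p)/2}=(A_0/16)^{(5-p)/4}\delta^{p-1}$, while $\|\e\|\ls\delta$. So Lemma \ref{MONO} applies if we take $A_0$ large and then $\delta_0$ small. Given $t>0$, we use it with $\xi(s)=\beta(t+s)/2$ for $0\le s\le t$. Since $\dot\xi=8\lambda^2$,
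\begin{multline}\label{conv}
\int\psi_\lambda(x-\beta t)\e^2(t)+\int_0^t\!\!\int\psi_x(\e_x^2+\lambda^2\e^2)\\
\ls\int\psi_\lambda\big(x-\tfrac{\beta t}2\big)\e^2(0)+\sum_k\int_0^\infty\psi_\lambda\big(x_k(s)-\tfrac{\beta(t+s)}2\big)(K+\eta^2)(s)\,ds .
\end{multline}
By dominated convergence, the right side tends to $0$ as $t\to+\infty$. With \eqref{Ulim}, this proves \eqref{asym} and completes the proof of Theorem \ref{TH} (ii).

\subsection{The energy space}

We prove Theorem \ref{TH} (iii). We have $E(u)=\mathcal F+\int(\frac12\e_x^2-G)$, and $|\mathcal F(t)-\mathcal F(0)|\ls\delta^2$ by \eqref{MF} and \eqref{ap}. Moreover,
\[
\int|G|\ls\|\e\|^2+\int|\e|^{p+1}\ls\delta^2+\delta^{p-1}\|\e\|_{H^1}^2 .
\]
So $E(u(t))\le E(u_0)$ implies $\|\e(t)\|_{H^1}\ls\|\e(0)\|_{H^1}+\delta$, which gives \eqref{stabH}.

Now consider an $H^1$ solution in a classical case, and let the constants depend on $\|u_0\|_{H^1}$ and $\beta$. Then $K$ and $\|\e\|_{L^\infty}$ are bounded. Hence $|g|\ls|\e|$, $|G|+|\NN|\ls\e^2$, $m\ls K^{1/2}+\eta$ and $|U_t|\ls\rho$. Take $\psi$ as in \S4.2 and set $v=-\e_{xx}-g$, so that $\e_t=v_x-\Psi$. For smooth solutions,
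\begin{align*}
\frac d{ds}\int\psi\big(\tfrac12\e_x^2-G\big)={}&-\frac32\int\psi_xv^2+\int(\psi_{xx}\e_x-\psi_xg)v-\dot\xi\int\psi_x\big(\tfrac12\e_x^2-G\big)\\
&-\int\psi\big(\e_x\Psi_x-g\Psi+\NN U_t\big)\\
\le{}&\ C\int\psi_x(\e_x^2+\e^2)+\int\psi\big(|\e_x\Psi_x|+|g\Psi|+|\NN U_t|\big).
\end{align*}
The integrated inequality extends to $u$: approximate $u$ in $C([0,t],H^1)$ by smooth solutions, keeping $U$ fixed. By \eqref{Psi}, the last integral is at most $C\sum_k\psi_\lambda(x_k-\xi)(K+\eta^2)$. By \S4.2, the integral over $[0,t]$ of the right side tends to $0$ as $t\to+\infty$. So do the boundary term at $s=0$ and $\int(\psi G)(t)$. Hence $\int\psi_\lambda(x-\beta t)\e_x^2(t)\to0$, and Theorem \ref{TH} is proved. \qed

\noindent{\bf Proof of Corollary \ref{COR}.}\quad Since $\|Q_{c_j}-Q_c\|_{H^1}\ls|c_j-c|$, both $u_0(x)$ and $u_0(-x)$ satisfy \eqref{hyp} with all speeds equal to $c$ and with $C\delta$ in place of $\delta$. Apply Theorem \ref{TH} to the solutions $u(t,x)$ and $u(-t,-x)$. \qed

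\section*{Appendix A: The approximate profile for $1<p\le3/2$}

We prove Lemma \ref{PROF} in the remaining case. Introduce the local speed $\sigma$ and the operator $\HH$:
\[
\sigma=\frac1R\sum_jc_jR_j\in[\cm/2,2\cM],\qquad\HH=-\partial_x^2+\sigma .
\]
All $x$-derivatives of $\sigma$ are bounded. We have $\HH R=\sum R_j^p\sim R^p$, and $R_x^2\le\sigma R^2$ by the Cauchy--Schwarz inequality. On bounded functions, $\HH$ has an inverse that preserves positivity.

\medskip
{\sl Claim.}\quad Let $h$ be bounded and continuous, and let $|s|<1$. If $|h|\ls R^s$, then $|\partial_x^n\HH^{-1}h|\ls R^s$ for $n\le2$. If $|h|\ls R^p$, then $|\partial_x^n\HH^{-1}h|\ls R$ for $n\le 2$. If all derivatives of $h$ obey the same bound as $h$, the conclusions hold for all $n$.

\medskip
Indeed,
\[
\HH(R^s)=(1-s)\sigma R^s+s(1-s)R^{s-2}R_x^2+sR^{s-1}\sum_jR_j^p .
\]
For $s\ge0$ this is at least $(1-s)\sigma R^s$. For $s<0$ it is at least $(1-s^2)\sigma R^s-R^{s+p-1}$, so that $\HH(R^s+C)\gtrsim R^s$ for large $C$, while $R^s+C\ls R^s$. The case $n=0$ now follows from the maximum principle. The derivatives are estimated from the equation, since $R(x)\sim R(x')$ for $|x-x'|\le1$.

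\medskip
{\sl Step 1. Iteration.}\quad Let $U^0=R$, $U^{i+1}=\HH^{-1}f(U^i)$ and $P^i=U^i-R$. Since $S\ge0$, the sequence is nondecreasing. By the claim, $|\partial_x^nU^i|\ls R$. The differences $d^i=U^{i+1}-U^i$ satisfy
\[
\HH d^0=S,\qquad\HH d^i=d^{i-1}\int_0^1f'(U^{i-1}+\tau d^{i-1})\,d\tau,
\]
and the last integral is $O(R^{p-1})$ together with its derivatives. Let $\ell$ be the least integer with $(\ell+1)(p-1)>1$. We start from \eqref{S1} with $\theta=1$ and apply the claim $\ell$ times. This gives $|\partial_x^n\HH d^i|\ls WR^{(i+1)(p-1)-1}$ for $i\le\ell$. We set $U=U^\ell$ and $P=P^\ell$. Since $f(U)-\HH U=\HH d^\ell$, we have for small $\kappa$
\begin{equation}\label{res}
|\partial_x^n(f(U)-\HH U)|\ls WR^\kappa .
\end{equation}
The same induction, without using the gain $R^{p-1}$, yields
\begin{equation}\label{Pi}
|\partial_x^nP^i|\ls W^\theta R^{p-2\theta}\qquad\text{for }\ \tfrac{p-1}2<\theta\le1 .
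\end{equation}
With $\frac12<\theta<\frac p2$, this is the first bound in \eqref{prof}.

\medskip
{\sl Step 2. Dependence on the parameters.}\quad Locally in $\Gamma$, the functions $f(U^i)$ decay exponentially in $x$ and $\nabla_\Gamma\sigma$ grows at most linearly. So the resolvent identity shows, by induction, that $U^i,U^i_x,U^i_{xx}$ are $C^1$ in $\Gamma$ with bounded derivatives. For any first order derivation $\DD$ in $(x,\Gamma)$,
\begin{equation}\label{DP}
\HH\DD P^{i+1}=f'(U^i)\DD P^i+\sum_j\big(f'(U^i)-f'(R_j)\big)\DD R_j+[\HH,\DD]P^{i+1}.
\end{equation}
Let $\DD=\partial_{c_k}$ or $\partial_{x_k}$. Then $|\DD R_j|\ls R_j^{3/4}$ and $[\HH,\DD]=-\DD\sigma=O(R^{-1/4})$. Also,
\[
|f'(U^i)-f'(R_j)|\ls(P^i)^{p-1}+\sum_{l\ne j}R_l^{p-1}.
\]
By \eqref{pair} and \eqref{Pi} with $\theta=\frac13$, the last two terms of \eqref{DP} are $O(W^{(p-1)/3}R^{1/12})$. The claim and induction on $i$ give the second bound in \eqref{prof}.

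\medskip
{\sl Step 3. The error.}\quad Now let $\DD=\sum_kc_k\partial_{x_k}+\sigma\partial_x$. Since $\sum_kc_k\partial_{x_k}R+(\sigma R)_x=0$,
\begin{equation}\label{Err}
\mathcal E=\DD P+\sigma_xP+(f(U)-\HH U)_x .
\end{equation}
Put $\Delta=R^{-2}\sum_{j<k}|c_j-c_k|R_jR_k$, so that $\Delta\ls\min(1,DR^{-2})$ and $|\sigma-c_j|R_j\le\Delta R$. It follows that $\DD R_j=(\sigma-c_j)R_j'=O(\Delta R)$, and that $\DD\sigma$ and $\partial_x^n\sigma$, $n\ge1$, are $O(\Delta)$. Moreover,
\[
[\HH,\DD]=-2\sigma_x\partial_x^2-\sigma_{xx}\partial_x-\DD\sigma .
\]
Let $\nu=(p-1)/4$. Using \eqref{Pi} with $\theta=5\nu/2$, we get
\[
\Delta R^p\ls D^{\frac12+\nu}R^{2\nu},\qquad
\Delta|\partial_x^nP^i|\ls(DR^{-2})^{\frac12-\nu}W^{\frac{5\nu}2}R^{1-\nu}=W^\nu D^{\frac12-\nu}(W^{3/2})^\nu R^\nu .
\]
Both are $O\big(W^\nu(D+W^{3/2})^{1/2}R^\nu\big)$. This bounds the last two terms of \eqref{DP}, hence $\partial_x^n\DD P$ for $n\le2$ by the claim. It also bounds $\partial_x^n(\sigma_xP)$. In view of \eqref{res} and \eqref{Err}, the third bound in \eqref{prof} holds for small $\kappa$. \qed

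\section*{Appendix B: Existence of admissible solutions}

We follow the compactness argument of Kato \cite{K}. Let $f_n$ be mollifications of $f$, normalized by $f_n(0)=0$, so that $|f_n'(s)|\ls1+|s|^{p-1}$. Let $u_{0,n}$ be Schwartz functions converging to $u_0$ in $L^2$. Since $p<5$, the corresponding equations have global smooth solutions $u_n$ \cite{K}. They conserve mass and energy, and satisfy \eqref{kato}, for $f_n$, with equality.

Take $\xi=0$ in that identity. Using $|s|^{p+1}\le\epsilon s^6+C_\epsilon s^2$ and \eqref{GN} with $r=6$, we bound
\[
\int_0^T\!\!\int e^{-\lambda|x|}\big((\partial_xu_n)^2+u_n^6\big)
\]
uniformly in $n$, for all $T,\lambda>0$. By the Aubin--Lions lemma, a subsequence converges to a weakly continuous map $u$, weakly in $L^2$ for every $t$ and strongly in $L^2_{\rm loc}$ for almost every $t$. As $p+1<6$, the nonlinear terms in \eqref{kdv} and \eqref{kato} converge. So does the term $(\psi_t+\psi_{xxx})u_n^2$, by dominated convergence. The terms $\int(\psi u^2)(t)$ and $\iint\psi_xu_x^2$ are weakly lower semicontinuous. Thus $u$ is admissible.

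If $u_0\in H^1$, take $u_{0,n}\to u_0$ in $H^1$. Then $u_n$ is bounded in $L^\infty(\R_+,H^1)$, and so is $u$. Mollifying \eqref{kdv} in $x$ shows that $\|u(t)\|=\|u_0\|$. So $u_n(t)\to u(t)$ strongly in $L^2$ for every $t$, and $E(u(t))\le E(u_0)$ follows.

In the classical cases we take $f_n=f$. By continuous dependence on the data, $u$ is then the solution given by the Cauchy theory.

\end{document}
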